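\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Long range correlations]
{Long range correlations in the anisotropic zero range process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the symmetric zero range process on $\Z^d$, $d\ge2$, with jump rates which
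depend on the direction, so that in general detailed balance fails and the stationary
measures are not explicit. For all rates with increments bounded away from $0$ and
$\infty$ we prove that the stationary density fluctuations are Gaussian, with the
structure factor predicted by fluctuating hydrodynamics. For generic rates this gives,
on a non empty open set of densities, truncated correlations which are not summable and
decay on average like the potential of a quadrupole.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge2$ and let $\eta(x)\in\{0,1,2,\dots\}$ be the number of particles at
$x\in\Z^d$. The particles move according to the generator
\begin{equation}\label{1.1}
Lf(\eta)=\sum_{x\in\Z^d}\sum_{e}g_e(\eta(x))\,\nabla_{x,e}f(\eta),\qquad
\nabla_{x,e}f(\eta)=f(\eta-\delta_x+\delta_{x+e})-f(\eta),
\end{equation}
where $e$ runs over $\pm e_1,\dots,\pm e_d$ and $g_{\pm e_i}=g_i$. Our only assumption
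is that for some $0<a_-\le a_+<\infty$
\begin{equation}\label{1.2}
g_i(0)=0,\qquad a_-\le a_i(k):=g_i(k+1)-g_i(k)\le a_+\quad\text{for all }i,k.
\end{equation}

The dynamics is local, conserves the mass and has no drift. If the $g_i$ are multiples
of one function it is the usual zero range process, which is reversible with respect to
product measures. In all other cases detailed balance fails. Indeed, let one of $k$
particles at the origin travel around an otherwise empty plaquette in the directions
$i,j$. The products of the rates for the two orientations have ratio
$g_i(k)g_j(1)/[g_j(k)g_i(1)]$. One may think of a gas whose jumps along different axes
are driven by thermostats at different temperatures. The question is what its steady
state looks like at large distances.

An answer was proposed in 1990 by Garrido, Lebowitz, Maes and Spohn \cite{GLMS} and by
Grinstein, Lee and Sachdev \cite{GLS}, see also van Beijeren \cite{vB}. A conservation
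law, anisotropy and the lack of detailed balance should together produce correlations
which decay only like $|x|^{-d}$, with no tuning of parameters. Maes and Redig \cite{MR}
studied this prediction for anisotropic zero range processes by expanding around
independent particles. These arguments are phenomenological or hold order by order in a
coupling constant. The proofs of long range correlations that we know concern systems
whose correlations obey closed equations, as in \cite{Spohn}, or limits of weak
interaction, as in \cite{Maes}. The general results on fluctuations out of equilibrium,
from Chang and Yau \cite{CY} to Jara and Menezes \cite{JM} and Landim and Sethuraman
\cite{LS}, hold for $d\le3$ and rely on a comparison with explicit product measures. No
such reference measure is available for \eqref{1.1}.

Here we prove the predicted form of the fluctuations for all rates which satisfy
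\eqref{1.2}, at every density and in every dimension $d\ge 2$. There is no small
parameter. We know of no earlier proof for this model, even for rates close to linear.

The strategy is taken from the work of De Masi, Presutti, Tsagkarogiannis and Vares on
the stirring process with births and deaths \cite{DPTV}. They bound truncated
correlations for short times, from an arbitrary configuration, using dual random walks
and the smallness of gradients. They then restart the process many times: the
correlation bounds show that at each restart the configuration is close to a
deterministic profile in a smoothed norm, and a stability estimate propagates the
errors. This scheme never refers to the invariant measure, which makes it suitable for
\eqref{1.1}. In \cite{DPTV} it reaches times logarithmic in the size of the system. We
have to reach infinite times with bounds of the optimal order, and for this we restart
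at geometrically growing times and feed the resulting bound back into the iteration.

\section{Main results}

The state space is $\Omega=\{\eta:\sum_x\eta(x)e^{-|x|}<\infty\}$, with $|x|$ the
Euclidean norm. We write $\tau_z\eta=\eta(z+\cdot)$ and
$D_xf(\eta)=f(\eta+\delta_x)-f(\eta)$, and $\|\cdot\|$ is the sup norm on $\Omega$. Let
$\cL$ be the class of functions $f$ such that $\sup_x e^{|x|}\|D_xf\|<\infty$ and
$f(\eta)=\lim_{R\to\infty} f(\eta\mathbf 1_{|\cdot|\le R})$. The process $\eta_t$ is
the increasing limit of processes with finitely many particles, as in \cite{Andjel}. Its
semigroup is $P_t$, and $\E_\eta$ is the expectation starting from $\eta$. Put
\[
A_n(\eta)=n^{-d}\sum_{x\in\{0,\dots,n-1\}^d}\eta(x),
\]
and let $\cM_\rho$ be the set of translation invariant probability measures under which
$A_n\to\rho$ in $L^1$. It contains all ergodic measures of density $\rho$, in
particular the product Poisson measure $\nu_\rho$.

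\begin{thm}\label{t1}
For each $\rho\ge0$ there is exactly one stationary measure $\mu_\rho$ in $\cM_\rho$. It
is ergodic under translations, and $\mu P_tf\to\mu_\rho(f)$ for all $\mu\in\cM_\rho$ and
$f\in\cL$. The functions $\Phi_i(\rho):=\mu_\rho[g_i(\eta(0))]$ are $C^1$ on
$[0,\infty)$, with $a_-\le\Phi_i'\le a_+$.
\end{thm}

Fix $\rho>0$ and let $(\eta_t)_{t\in\R}$ be the stationary process with marginal
$\mu_\rho$. For $H\in C_c^\infty(\R^d)$ set
\[
Y^N_t(H)=N^{-d/2}\sum_xH(x/N)\,[\eta_{tN^2}(x)-\rho],\qquad
\hat H(k)=\int e^{-ik\cdot x}H(x)\,dx .
\]
Our main result is the following.

\begin{thm}\label{t2}
There is $C$ such that $\Var_{\mu_\rho}(A_n)\le Cn^{-d}$ for all $n$. As $N\to\infty$
the finite dimensional distributions and the covariances of $Y^N$ converge to those of
the centered Gaussian field $Y$ with
\begin{equation}\label{2.1}
\E[Y_t(H)Y_{t'}(H')]=\int\frac{dk}{(2\pi)^d}\,
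e^{-|t-t'|\sum_i\Phi_i'k_i^2}\,S(k)\,\hat H(k)\overline{\hat H'(k)},
\end{equation}
where
\begin{equation}\label{2.2}
S(k)=\frac{\sum_i\Phi_i(\rho)\,k_i^2}{\sum_i\Phi'_i(\rho)\,k_i^2}.
\end{equation}
\end{thm}

When the $g_i$ are proportional, $S$ is a constant, the compressibility. In general it
depends on the direction of $k$. To see what this means in real space, let
$v(x)=\mu_\rho[(\eta(0)-\rho)(\eta(x)-\rho)]$ and, for $x\ne0$,
\begin{equation}\label{2.3}
U(x)=\frac{1}{|\mathbb S^{d-1}|\sqrt{\Phi_1'\cdots\Phi_d'}}
\sum_i\frac{\Phi_i}{\Phi_i'}\;\frac{|y|^2-d\,y_i^2}{|y|^{d+2}},\qquad
y_i=\frac{x_i}{\sqrt{\Phi_i'}} .
\end{equation}

\begin{cor}\label{c1}
{\rm(i)} If $H,H'\in C_c^\infty(\R^d)$ have disjoint supports, then
\[
\lim_{N\to\infty}N^{-d}\sum_{x,y}H(x/N)H'(y/N)\,v(x-y)=\iint H(x)H'(y)\,U(x-y)\,dx\,dy .
\]
{\rm(ii)} If the numbers $\Phi_i(\rho)/\Phi'_i(\rho)$ are not all equal, then
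\[
\liminf_{R\to\infty}\frac1{\log R}\sum_{|x|\le R}|v(x)|>0 .
\]
{\rm(iii)} Suppose that for some $i,j$ the ratio $g_i(k)/g_j(k)$ does not converge to
$g_i(1)/g_j(1)$ as $k\to\infty$. Then the densities at which the hypothesis of
{\rm(ii)} holds form a non empty open set.
\end{cor}

The condition in (iii) is open and dense for the uniform distance between the
increments $a_i(k)$: a small change of $a_i(0)$ modifies $g_i(1)/g_j(1)$ and not the
behavior of the ratio at infinity. An example is $g_1(k)=k+\mathbf 1_{k\ge1}$ and
$g_i(k)=k$ for $i\ge2$.

We obtain the $|x|^{-d}$ law in the averaged form (i), and not pointwise. We expect the
conclusion of (iii) whenever the $g_i$ are not proportional, but we do not prove this.
The lattice gases with exclusion considered in \cite{GLMS} are not covered.

\medskip
{\bf Scheme of proofs.} Section \ref{s3} collects estimates on one balanced random
walk. In Section \ref{s4} such a walk, the second class particle, is used to write
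truncated correlations as time integrals. The integrand involves the difference of the
laws of two walks started at neighboring sites, which we call the dipole. In Section
\ref{s5} a first iteration of short time bounds constructs $\mu_\rho$. In Section
\ref{s6} we show that the walk is diffusive whenever the configuration has an almost
constant density. Section \ref{s7} contains the second iteration, which bounds the
dipole in terms of the truncated correlations. In Section \ref{s8} the two bounds are
played against each other, and the limit is computed in Section \ref{s9}.

Some tools come from homogenization. Random walk representations of covariances are
used for gradient interfaces in \cite{NS,GOS}. The improvement of regularity from scale
to scale in Section \ref{s7} goes back to Avellaneda and Lin \cite{AL}, see \cite{ArL}
for random coefficients. A self-improving inequality between fluctuations and
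regularity, like the one in Section \ref{s8}, appears in \cite{GNO}. In \cite{ArL,GNO}
the mixing of the environment is a hypothesis, while here it has to be proved.

\section{A single random walk with balanced rates}\label{s3}

Let $a_i(t,x)\in[a_-,a_+]$ be piecewise constant in $t$ and otherwise arbitrary. Let
$X_t$ jump from $x$ to each of $x\pm e_i$ at rate $a_i(t,x)$, and call $K_{s,t}(x,z)$
its transition probability. Its generator is $\sum_ia_i(t,x)\Delta_i$, with $\Delta_i$
the discrete second derivative in the direction $i$. Until Proposition \ref{p5.1}
included, constants depend only on $d$ and $a_\pm$ unless otherwise indicated.

The walk is a martingale. Its coordinates are orthogonal, with brackets
$2\int_0^ta_i(s,X_s)ds$. Doob's inequality for the exponentials of the coordinates
gives
\begin{equation}\label{3.1}
E\exp\Big\{\lambda\sup_{s\le t}|X_s-X_0|\Big\}\le Ce^{C\lambda^2t},\qquad 0\le\lambda\le2 .
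\end{equation}
We quote two results, the discrete forms of the Krylov--Safonov and Krylov estimates.
See \cite{DG,DGR} for continuous time and \cite{KT} for discrete time.

\begin{itemize}
\item There is $\beta_0\in(0,1)$ such that, if $|u|\le1$ and
$\partial_su+\sum_ia_i\Delta_iu=0$ in $[0,t]\times\Z^d$, then
$|u(0,x)-u(0,y)|\le C(|x-y|/\sqrt t)^{\beta_0}$. This is the H\"older estimate which
follows from the parabolic Harnack inequality.
\item Let $R\ge1$ and let $\zeta$ be the exit time from $\{|x|\le R\}$. The parabolic
maximum principle gives, for $f\ge0$ and any starting point,
\begin{equation}\label{3.2}
E\int_0^{\zeta\wedge R^2}f(s,X_s)\,ds\le
CR^2\Big(R^{-d-2}\int_0^{R^2}\sum_{|x|\le R}f(s,x)^{d+1}ds\Big)^{\frac1{d+1}}.
\end{equation}
\end{itemize}

Set $\beta=\beta_0/2$. The first result, applied to $u(s,\cdot)=K_{s,t}h$ with
$|h|\le1$, gives
\begin{equation}\label{3.3}
\sum_z|K_{0,t}(x,z)-K_{0,t}(y,z)|\le C\Big(\frac{|x-y|}{\sqrt t}\Big)^{\beta}
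\end{equation}
(and the same with $\beta_0$). By the Schwarz inequality and \eqref{3.1}, for $t\ge1$,
\begin{equation}\label{3.4}
\sum_z|K_{0,t}(x,z)-K_{0,t}(y,z)|\Big(1+\frac{|z|^2}t\Big)\le
C\Big(\frac{|x-y|}{\sqrt t}\Big)^{\beta}\Big(1+\frac{|x|^2+|y|^2}t\Big).
\end{equation}

\begin{lemma}\label{l3.1}
There is $\gamma>0$ such that $K_{0,t}(x,B)\le C(n^2/t)^\gamma$ for all $x$, $t$ and all
cubes $B$ of side $n\ge1$.
\end{lemma}

\begin{proof}
We may suppose $0\in B$. Let $\phi(s,x)=s^{-\gamma}(1+y)^{-1}$, where $y=bx_1^2/s$ and
$b=1/(12a_+)$. For $a\in[a_-,a_+]$,
\[
\frac s\phi\,(\partial_s\phi-a\,\partial_{1}^2\phi)
=-\gamma+\frac y{1+y}-ab\,\frac{6y-2}{(1+y)^2}
\ge-\gamma+\frac{y}{2(1+y)}+\frac{2a_-b}{(1+y)^2}.
\]
Choose $2\gamma>0$ equal to the infimum over $y\ge0$ of the sum of the last two terms.
Since $|\Delta_1\phi-\partial_1^2\phi|\le Cs^{-2}\phi$ for $s\ge1$, there is $s_0\ge1$
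such that $\partial_s\phi\ge a\Delta_1\phi$ for $s\ge s_0$. Thus
$\phi(s_0n^2+t-r,X_r)$, $r\le t$, is a supermartingale, and
$E\phi(s_0n^2,X_t)\le t^{-\gamma}$. On $B$ we have
$\phi(s_0n^2,\cdot)\ge cn^{-2\gamma}$.
\end{proof}

\section{Integral formulas for the truncated correlations}\label{s4}

\noindent{\bf Definition 1.} [{\em The second class particle}]
Given a trajectory $(\eta_t)$, let $X_t$ be the walk of Section \ref{s3} with
$a_i(t,x)=a_i(\eta_t(x))$. From now on $K_{s,t}$ is its kernel. It is a function of the
trajectory in $[s,t]$.

\medskip
Since $g_i(k)+a_i(k)=g_i(k+1)$, the process $\eta_t+\delta_{X_t}$ has again generator
$L$. This gives the formula which replaces duality:
\begin{equation}\label{4.1}
D_xP_tf(\eta)=\E_\eta\Big[\sum_zK_{0,t}(x,z)\,D_zf(\eta_t)\Big],\qquad f\in\cL .
\end{equation}
By \eqref{3.1}, $P_t$ maps $\cL$ into itself. Let $M^{x,e}_t$ be the number of jumps
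from $x$ to $x+e$ up to time $t$, minus $\int_0^tg_e(\eta_s(x))ds$. These are orthogonal
martingales, and for $f\in\cL$
\begin{equation}\label{4.2}
f(\eta_t)=P_tf(\eta_0)+\sum_{x,e}\int_0^t\nabla_{x,e}P_{t-s}f(\eta_{s^-})\,dM^{x,e}_s .
\end{equation}
For finitely many particles this is It\^o's formula. It extends to $\Omega$ because the
integrands are bounded by $C_{f,t}e^{-|x|}$. With
$\Gamma f=\sum_{x,e}g_e(\eta(x))(\nabla_{x,e}f)^2$ we get
\begin{equation}\label{4.3}
\E\big[f(\eta_t)-P_tf(\eta_0)\big]^2=\int_0^t\E\,\Gamma(P_{t-s}f)(\eta_s)\,ds .
\end{equation}
We shall often use that $\nabla_{x,e}f(\eta)=(D_{x+e}f-D_xf)(\eta-\delta_x)$.

In the rest of the section the initial law is translation invariant with
$\E\eta_0(0)=\rho<\infty$. Then $\E\eta_t(x)=\rho$ for all $t$ and $x$.

\begin{lemma}\label{l4.1}
Let $\ell\ge1$, $F\in\cL$ and $\|D_xF\|\le e^{-2|x|/\ell}$ for all $x$. Then
\begin{equation}\label{4.4}
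\|D_xP_tF\|\le Ce^{Ct/\ell^2}e^{-2|x|/\ell},\qquad
\|D_xP_tF-D_yP_tF\|\le C\Big(\frac{|x-y|}{\sqrt t}\Big)^\beta,
\end{equation}
and for $t\le\ell^2$
\begin{equation}\label{4.5}
\E\big[F(\eta_t)-P_tF(\eta_0)\big]^2\le C\rho\,\ell^{\,d+2-\beta}.
\end{equation}
\end{lemma}

\begin{proof}
\eqref{4.4} follows from \eqref{4.1}, \eqref{3.1} and \eqref{3.3}. Multiplying its two
bounds we get $\Gamma(P_sF)\le Cs^{-\beta/2}\sum_x\eta(x)e^{-2|x|/\ell}$ for
$s\le\ell^2$. We insert this in \eqref{4.3}.
\end{proof}

\begin{lemma}\label{l4.2}
Let $m_t(x,\eta)=\E_\eta[\eta_t(x)]$. Then
$\E|m_t(z,\eta_0)-m_t(0,\eta_0)|\le C\rho\,(|z|/\sqrt t)^\beta$.
\end{lemma}

\begin{proof}
Fix $\eta$ and a cube $B$. There is a function $F(\xi)=\sum_{y\in B}s_y\xi(y)$, with
signs $s_y$ depending on $\eta$, such that
\[
\sum_{y\in B}|m_t(y+z,\eta)-m_t(y,\eta)|=P_tF(\tau_z\eta)-P_tF(\eta).
\]
We pass from $\eta$ to $\tau_z\eta$ by moving the particles one at a time. By
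\eqref{4.1}, \eqref{3.1} and \eqref{3.3}, moving a particle from $x$ to $x-z$ changes
$P_tF$ by at most
\[
\min\big\{C(|z|/\sqrt t)^\beta,\;C_{t,z}\,e^{-\dist(x,B)}\big\},
\]
whatever the signs are. We sum over the particles, take the expectation, divide by
$|B|$ and let $B\uparrow\Z^d$.
\end{proof}

\noindent{\bf Definition 2.} [{\em The dipole}]
Given $e$, let $\si_t(z)=K_{0,t}(e,z)-K_{0,t}(0,z)$. Since $X$ is a martingale,
\begin{equation}\label{4.6}
\sum_z\si_t(z)=0,\qquad \sum_z z\,\si_t(z)=e .
\end{equation}
We write
\[
[\si]_\ell=\sum_z|\si(z)|\Big(1+\frac{|z|^2}{\ell^2}\Big),\qquad
\si\star H(x)=\sum_z\si(z)H(x+z).
\]
The dipole is studied under the measure $\hP_{s,e}$ on trajectories defined by
\[
\hE_{s,e}[\Psi]=\E\big[g_e(\eta_s(0))\,\E_{\eta_s-\delta_0}[\Psi]\big].
\]
Its total mass is at most $a_+\rho$.

\medskip
Let $F(\eta)=\sum_xH(x)\eta(x)$ with $H$ finitely supported. If $\eta(x)\ge1$, then
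\eqref{4.1} gives
$\nabla_{x,e}P_tF(\eta)=\E_{\tau_x\eta-\delta_0}[\si_t\star H(x)]$. By Jensen's
inequality and translation invariance, for any deterministic $\phi\in\ell^2(\Z^d)$,
\begin{equation}\label{4.7}
\sum_x\E\Big[g_e(\eta_s(x))\big(\nabla_{x,e}P_tF(\eta_s)-\phi(x)\big)^2\Big]
\le\hE_{s,e}\|\si_t\star H-\phi\|_2^2 .
\end{equation}
Here and below $\|\cdot\|_q$ is the norm of $\ell^q(\Z^d)$.

\section{The stationary measure}\label{s5}

The bound \eqref{4.5} is useful only for times not much longer than the square of the
size of the observable. We remove this restriction by iteration. We shall use the
Poincar\'e inequality for the Poisson measure,
\begin{equation}\label{5.0}
\Var_{\nu_\rho}(f)\le\rho\sum_x\nu_\rho[(D_xf)^2].
\end{equation}

\begin{prop}\label{p5.1}
Let the process start from $\nu_\rho$. There is $\kappa>0$ such that
\begin{equation}\label{5.1}
\sup_t\E|A_n(\eta_t)-\rho|\le C(\rho+\sqrt\rho)\,n^{-\kappa},\qquad n\ge2 .
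\end{equation}
Moreover $\sup_t\E|\eta_t(0)-\rho|=o(\rho)$ as $\rho\to\infty$.
\end{prop}

\begin{proof}
Let $1\le n\le n'\le\ell$. Lemma \ref{l4.1} applies to $cn^dA_n$ and to $cn^dA_{n'}$,
for a suitable $c>0$. If $t\le\ell^2$, then \eqref{4.4}, \eqref{4.5} and \eqref{5.0}
give
\begin{equation}\label{5.2}
\E|A_n(\eta_t)-\rho|+\E|A_{n'}(\eta_t)-\rho|\le C\sqrt\rho\,n^{-d}\ell^{(d+2-\beta)/2}.
\end{equation}
If $t>\ell^2$ we restart the process at time $t-\ell^2$. By \eqref{4.5},
$(A_n-A_{n'})(\eta_t)$ differs from $P_{\ell^2}(A_n-A_{n'})(\eta_{t-\ell^2})$ by at most
the right hand side of \eqref{5.2} in $L^1$. The latter function is an average of
differences $m_{\ell^2}(x,\cdot)-m_{\ell^2}(y,\cdot)$ with $|x-y|\le\sqrt d\,n'$, to
which Lemma \ref{l4.2} applies. Hence for all $t$
\begin{equation}\label{5.3}
\E|A_n(\eta_t)-A_{n'}(\eta_t)|\le
C\sqrt\rho\,n^{-d}\ell^{(d+2-\beta)/2}+C\rho\,(n'/\ell)^\beta .
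\end{equation}
Take $\delta=\beta/(4d+8)$, $n'=\lceil n^{1+\delta}\rceil$ and $\ell=2n^{1+2\delta}$.
Since $d\ge2$, the right hand side of \eqref{5.3} is at most
$C(\sqrt\rho\,n^{-\beta/4}+\rho\,n^{-\delta\beta})$. We sum along $n_0=n\ge 2$,
$n_{k+1}=\lceil n_k^{1+\delta}\rceil$. For fixed $t$, $A_{n_k}(\eta_t)\to\rho$ in $L^1$
by \eqref{5.2}. This proves \eqref{5.1} with $\kappa=\delta\beta$.

Finally, \eqref{5.3} for the triple $(1,n,n^2)$ and \eqref{5.1} give
\[
\E|\eta_t(0)-\rho|\le C\sqrt\rho\,n^{d+2}+C\rho\,n^{-\kappa}.
\]
We divide by $\rho$, and let first $\rho$ and then $n$ go to infinity.
\end{proof}

\noindent{\bf Definition 3.} [{\em Flat sequences}]
A sequence of possibly random configurations $\eta^n$ is $\rho$-flat at the scales
$\ell_n\to\infty$ if
\[
\sup_n\ell_n^{-d}\,\E\sum_x\eta^n(x)e^{-|x|/\ell_n}<\infty,\qquad
\ell_n^{-d}\sum_{x\in\ell_nQ}\eta^n(x)\to\rho|Q|\ \text{ in }L^1
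\]
for every cube $Q\subset\R^d$.

\medskip
A fixed law in $\cM_\rho$ is $\rho$-flat at any scales, as one sees by tiling $\ell_nQ$
with cubes of a large fixed side. By \eqref{5.1} the same is true of the laws
$\nu_\rho P_{s_n}$, for arbitrary times $s_n$. The next lemma is our stability
estimate.

\begin{lemma}\label{l5.2}
Let $\eta^n$ and $\xi^n$ be $\rho$-flat at the scales $\ell_n$. Let $f\in\cL$, $t>0$,
$Q$ a cube and $F_n=\sum_{x\in\ell_nQ}f\circ\tau_x$. Then
\[
\E\big|P_{t\ell_n^2}F_n(\eta^n)-P_{t\ell_n^2}F_n(\xi^n)\big|=o(\ell_n^d).
\]
\end{lemma}

\begin{proof}
Constants may depend on $f,t,Q$ and on the two sequences. For large $n$ we have
$\|D_xF_n\|\le Ce^{-2|x|/\ell_n}$, so we can use \eqref{4.4}. We make the two
configurations equal in three steps, and bound the expected change of
$P_{t\ell_n^2}F_n$ in each. Deleting the particles outside $[-R\ell_n,R\ell_n)^d$ costs
at most $Ce^{-R}\ell_n^d$. We divide the remaining region into cubes of side
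$\theta\ell_n$ and delete particles until the two configurations have the same number
in each cube. This costs $o(\ell_n^d)$. Moving the particles inside these cubes costs
at most $CR^d\theta^\beta\ell_n^d$. We let $n\to\infty$, $\theta\to0$ and $R\to\infty$,
in this order.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}, except for the last assertion.}
Let $f\in\cL$. By Lemma \ref{l5.2} and translation invariance,
$\nu_\rho P_{s_n+\ell_n^2}f-\nu_\rho P_{\ell_n^2}f\to0$ for any $\ell_n\to\infty$ and
$s_n\ge0$. Thus $\nu_\rho P_tf$ converges. By the same lemma $\mu P_tf$ has the same
limit for every $\mu\in\cM_\rho$.

The measures $\nu_\rho P_t$ have density $\rho$, so they are tight and converge weakly
to a translation invariant measure $\mu_\rho$. By \eqref{5.1} and Fatou's lemma,
$\mu_\rho\in\cM_\rho$. In particular no mass is lost in the limit, so the occupation
numbers are uniformly integrable and $\nu_\rho P_tf\to\mu_\rho(f)$ for all $f\in\cL$.
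Since $P_s\cL\subset\cL$, the measure $\mu_\rho$ is stationary. It is the only
stationary measure in $\cM_\rho$, because it attracts all of $\cM_\rho$.

Let now the process start from $\mu_\rho$ and let $F_n$ be as in Lemma \ref{l5.2}. That
lemma, applied to two independent samples, shows that
$\ell_n^{-d}P_{\ell_n^2}F_n(\eta_0)\to|Q|\mu_\rho(f)$ in $L^1$. By \eqref{4.5} the
difference between this variable and $\ell_n^{-d}F_n(\eta_{\ell_n^2})$ has second
moment $O(\ell_n^{2-d-\beta})$. By stationarity the spatial averages of $f$ converge to
a constant, so $\mu_\rho$ is ergodic. \qed

\medskip
Taking $\xi^n$ with law $\mu_\rho$ in Lemma \ref{l5.2}, we obtain local equilibrium. If
the process starts from a $\rho$-flat sequence, then
\begin{equation}\label{5.4}
\ell_n^{-d}\sum_{x\in\ell_nQ}\E f(\tau_x\eta_{t\ell_n^2})\to|Q|\,\mu_\rho(f),
\qquad f\in\cL,\ t>0 .
\end{equation}

\section{The second class particle in a flat background}\label{s6}

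From now on constants may also depend on $\rho$ and on the rates.

\begin{prop}\label{p6.1}
For each $\rho\ge0$ there are $\bar a_i(\rho)\in[a_-,a_+]$ with the following property.
Let the process start from a sequence which is $\rho$-flat at the scales $\ell_n$, and
let $X_0=x_n=O(\ell_n)$. Then for every $t>0$, under the joint law of $(\eta,X)$,
\[
\ell_n^{-2}\int_0^{t\ell_n^2}a_i(\eta_s(X_s))\,ds\to t\,\bar a_i(\rho)\quad\text{in }L^1 .
\]
\end{prop}

\begin{proof}
Let $\psi_s(\eta)=\E_\eta[\sum_zK_{0,s}(0,z)a_i(\eta_s(z))]\in[a_-,a_+]$. Adding a
particle at $y$ amounts to adding another second class particle. The walk from $0$ is
not affected until it meets that particle, and each of the two jumps at rate at most
$2da_+$. So $\|D_y\psi_s\|$ is at most $a_+$ times the probability that a Poisson
variable of mean $4da_+s$ is at least $|y|$, and $\psi_s\in\cL$. By \eqref{3.3},
\[
\|\psi_s\circ\tau_x-\psi_s\|\le C(|x|/\sqrt s)^\beta .
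\]
Choose a weak limit point of $\psi_s$ in $L^2(\mu_\rho)$ as $s\to\infty$. It is
translation invariant, hence equal to a constant $\bar a_i(\rho)$. Given $\eps>0$, by
Mazur's lemma there is a finite convex combination $\psi=\sum_jc_j\psi_{s_j}$ such that
$f:=|\psi-\bar a_i(\rho)|$ has $\mu_\rho(f)\le\eps$. Note that $f$ is bounded and
belongs to $\cL$.

By the Markov property of $(\eta,X)$, the bounded variables
$a_i(\eta_{s+s_j}(X_{s+s_j}))-\psi_{s_j}(\tau_{X_s}\eta_s)$ are centered, and they are
orthogonal for values of $s$ which differ by more than $s_j$. In the statement we can
therefore replace $a_i(\eta_s(X_s))$ by $\psi(\tau_{X_s}\eta_s)$, with an error which
vanishes in $L^2$. Take $R\ge\sqrt t$ with $|x_n|\le R\ell_n/2$ for all $n$. We apply
\eqref{3.1} and \eqref{3.2} for a fixed trajectory $(\eta_s)$, and then Jensen's
inequality:
\begin{multline*}
\ell_n^{-2}\,\E\int_0^{t\ell_n^2}f(\tau_{X_s}\eta_s)\,ds\\
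\le C_te^{-R/2}+C_R\Big(\ell_n^{-d-2}\int_0^{t\ell_n^2}
\sum_{|x|\le R\ell_n}\E f(\tau_x\eta_s)\,ds\Big)^{\frac1{d+1}} .
\end{multline*}
By \eqref{5.4} and bounded convergence, the upper limit of the last term is at most
$C_{R,t}\,\eps^{1/(d+1)}$. We let $\eps\to0$ and then $R\to\infty$.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{t1}.}
For $f\in\cL$ we have $\frac d{d\rho}\nu_\rho(f)=\sum_x\nu_\rho(D_xf)$. By \eqref{4.1}
and translation invariance,
\[
\frac d{d\rho}\,\nu_\rho P_s[g_i(\eta(0))]=\nu_\rho(\psi_s).
\]
By Proposition \ref{p6.1}, $T^{-1}\int_0^T\nu_\rho(\psi_s)ds\to\bar a_i(\rho)$.
Dominated convergence gives $\Phi_i(\rho)=\int_0^\rho\bar a_i(r)dr$. Let
$\rho_n\to\rho$ and choose $\ell_n\to\infty$ so fast that
$\ell_n^{-2}\int_0^{\ell_n^2}\nu_{\rho_n}(\psi_s)ds-\bar a_i(\rho_n)\to0$. The sequence
$\nu_{\rho_n}$ is $\rho$-flat, so $\bar a_i(\rho_n)\to\bar a_i(\rho)$. Thus
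$\Phi_i\in C^1$ and $\Phi_i'=\bar a_i$. \qed

\medskip
We fix $\rho>0$ and call $G_t$ the heat semigroup on $\R^d$ with generator
$\sum_i\Phi_i'(\rho)\partial_i^2$.

\medskip
\noindent{\bf Definition 4.} [{\em Good configurations}]
Let $0<\theta\le\frac12$ and $\ell\ge\theta^{-2}$. A configuration is
$(\ell,\theta)$-good if $\Z^d$ can be partitioned into cubes $B$ of side
$\lceil\theta\ell\rceil$ which all satisfy
\begin{equation}\label{6.1}
\Big|\frac1{|B|}\sum_{x\in B}\eta(x)-\rho\Big|\le
\theta\Big(1+\frac{\dist(0,B)}\ell\Big)^d .
\end{equation}

\begin{cor}\label{c6.2}
Let $t,\delta>0$ and $p\ge1$. Let $\cH$ be a locally equicontinuous family of functions
on $\R^d$, all bounded by one multiple of $1+|x|^2$, and put
\[
\Theta_\ell=\sup_{h\in\cH}\max_{|x|\le\ell}
\Big|\sum_zK_{0,t\ell^2}(x,z)h(z/\ell)-G_th(x/\ell)\Big| .
\]
Then $\Theta_\ell$ is bounded uniformly in $\ell\ge1$ and in the trajectory. There is
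$\theta$ such that $\E_\eta[\Theta_\ell^p]\le\delta$ for all $\ell\ge\theta^{-2}$ and
all $(\ell,\theta)$-good $\eta$.
\end{cor}

\begin{proof}
The uniform bound follows from \eqref{3.1}. If the second assertion fails, there are
$\theta_n\to0$ and $(\ell_n,\theta_n)$-good configurations $\eta^n$ for which it fails.
They form a $\rho$-flat sequence, and it suffices to show that $\Theta_{\ell_n}\to0$ in
probability.

By \eqref{3.1} and the Ascoli--Arzel\`a theorem it is enough to consider one function
$h$. By \eqref{3.4} it is enough to consider one sequence of starting points $x_n$,
with $x_n/\ell_n$ convergent. We realize the processes on a common probability space.
By Proposition \ref{p6.1}, every subsequence has a further subsequence with the
following property. For almost all trajectories $(\eta_s)$, the brackets of the
martingales $X_{s\ell_n^2}/\ell_n$ converge to $2s\Phi_i'$ in probability under the
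conditional law of $X$, for all rational $s$. The martingale central limit theorem,
\cite[Theorem 7.1.4]{EK}, and the uniform integrability given by \eqref{3.1} conclude
the proof.
\end{proof}

\section{Bounds on the dipole}\label{s7}

The exponent $\beta$ in \eqref{3.4} is small, while we need $\si_t$ to decay like the
gradient of a heat kernel. Let the initial law be translation invariant with density
$\rho$. Fix $T>0$ and suppose that
\[
V=V(T):=1+\sup_{t\le T}\,\sup_n\,n^d\,\E[A_n(\eta_t)-\rho]^2
\]
is finite. The constants in this section do not depend on $T$, $V$ or the initial law.

\begin{lemma}\label{l7.1}
If $s+t\le T$ and $\ell\ge\theta^{-2}$, then
\[
\hP_{s,e}\big[\eta_t\text{ is not }(\ell,\theta)\text{-good}\big]\le C_\theta V\ell^{-d}.
\]
\end{lemma}

\begin{proof}
Fix a partition into cubes of side $m=\lceil\theta\ell\rceil$. Let $\mathcal G$ be the
event that, in the original process, $\eta_{s+t}$ satisfies \eqref{6.1} for all these
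cubes with the right hand side multiplied by $2^{-d-1}$. By the Chebyshev inequality
\[
\Pp[\mathcal G^c]\le C_\theta Vm^{-d}\sum_B\Big(1+\frac{\dist(0,B)}\ell\Big)^{-2d}
\le C_\theta V\ell^{-d}.
\]
Note that $m^{-d}\le\theta/2$. Hence on $\mathcal G$, for every $|x|\le\ell$, any
configuration obtained from $\tau_x\eta_{s+t}$ by deleting one particle is good.

By Definition 1, the process started from $\eta_s-\delta_0$ can be realized as the
original one with one particle deleted. We bound $g_e(\eta_s(0))$ by $a_+\eta_s(0)$,
and we use translation invariance to average the position of the origin over a cube of
side $n=\lceil\ell/d\rceil$. The quantity in the statement is then at most
\[
a_+\E\big[A_n(\eta_s)\mathbf 1_{\mathcal G^c}\big]\le
2a_+\rho\,\Pp[\mathcal G^c]+\frac{2a_+}\rho\,\E[A_n(\eta_s)-\rho]^2
\le C_\theta V\ell^{-d}.\qedhere
\]
\end{proof}

We fix $p>2$ such that $p(1-\beta)<2$.

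\begin{prop}\label{p7.2}
For $1\le t\le T-s$,
\[
\Big(\hE_{s,e}\,[\si_t]_{\sqrt t}^{\,p}\Big)^{1/p}\le C\,V^{(1-\beta)/d}\,t^{-1/2}.
\]
\end{prop}

\begin{proof}
Let $M\ge2$, to be chosen. Put $\ell_k=M^k$, $t_0=0$, $t_{k+1}=t_k+\ell_{k+1}^2$ and
$b_k=[\si_{t_k}]_{\ell_k}$. For $k\ge1$ we have $\ell_k^2\le t_k\le2\ell_k^2$, so by
\eqref{3.4}
\begin{equation}\label{7.1}
b_k\le C\ell_k^{-\beta}
\end{equation}
for every trajectory. This also holds for $k=0$.

{\em One step.} Write $\ell=\ell_{k+1}$. Then $b_{k+1}$ is the supremum of
$\sum_z\si_{t_k}(z)u(z)$ over the functions $u=K_{t_k,t_{k+1}}h$ with
$|h(z)|\le1+|z|^2/\ell^2$. By \eqref{3.1}, \eqref{3.4} and multilinear interpolation,
\[
K_{t_k+\ell^2/2,\,t_{k+1}}h(z)=\tilde h(z/\ell),
\]
where $\tilde h$ belongs to a family $\cH$ as in Corollary \ref{c6.2} which depends
only on $d$ and $a_\pm$. Let $\Theta^{(k)}$ be the variable $\Theta_\ell$ of that
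corollary, with this family and $t=\frac12$, computed for the trajectory shifted by
$t_k$.

The function $G_{1/2}\tilde h$ and its first two derivatives are bounded on the unit
ball, uniformly in $\tilde h\in\cH$. Let $q(z)$ be the first order Taylor polynomial of
$G_{1/2}\tilde h(z/\ell)$ at $0$. Its gradient is at most $C/\ell$, and
\[
|u(z)-q(z)|\le\Theta^{(k)}+C|z|^2/\ell^2\qquad\text{for all }z .
\]
For $|z|\le\ell$ this is Taylor's formula. For $|z|>\ell$ both $|u|$ and $|q|$ are at
most $C|z|^2/\ell^2$. By \eqref{4.6}, $\sum_z\si_{t_k}(z)q(z)=e\cdot\nabla q$.
Therefore
\begin{equation}\label{7.2}
b_{k+1}\le\frac{C_0}{\ell_{k+1}}+\Big(\frac{C_0}{M^2}+\Theta^{(k)}\Big)b_k ,
\end{equation}
with $C_0$ independent of $M$.

{\em Iteration.} We take $M\ge4C_0$, and then $\theta$ as in Corollary \ref{c6.2} with
$\delta=(4M)^{-p}$. Let $\mathcal B_k$ be the event that $\eta_{t_k}$ is not
$(\ell_{k+1},\theta)$-good, and the whole space if $\ell_{k+1}<\theta^{-2}$. By Lemma
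\ref{l7.1}, as long as $s+t_k\le T$,
\[
\hP_{s,e}[\mathcal B_k]\le C\min\{1,V\ell_k^{-d}\}.
\]
The variable $b_k$ is determined by the trajectory up to time $t_k$. Outside
$\mathcal B_k$ we restart the process at $t_k$ and apply Corollary \ref{c6.2}. On
$\mathcal B_k$ we use \eqref{7.1} and the uniform bound on $\Theta^{(k)}$. For
$w_k=\ell_k(\hE_{s,e}b_k^p)^{1/p}$, \eqref{7.2} gives
\[
w_{k+1}\le\tfrac12w_k+C+C\ell_k^{1-\beta}\min\{1,V\ell_k^{-d}\}^{1/p}
\le\tfrac12w_k+CV^{(1-\beta)/d},
\]
where we used $1/p\ge(1-\beta)/d$. Hence $w_k\le CV^{(1-\beta)/d}$. If
$t_k\le t\le t_{k+1}$ and $t\ge1$, then $\sqrt t$ is comparable to $\ell_k$ and
$[\si_t]_{\sqrt t}\le Cb_k$ by \eqref{3.1}.
\end{proof}

\section{Long times}\label{s8}

We now show that $V$ is bounded. Let $F(\eta)=\sum_xH(x)\eta(x)$, where $H$ is
supported in a cube of side $n\ge1$ and
\begin{equation}\label{8.1}
|H|\le1,\qquad \|H(\cdot+z)-H\|_2^2\le2d\,n^{d-1}|z|\quad\text{for all }z .
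\end{equation}
The indicator of the cube satisfies these conditions. If $H\in C_c^\infty(\R^d)$, so
does a fixed multiple of $H(\cdot/N)$, with $n$ of the order of $N$. Put
$\omega(r)=\min\{r^{-1/2},r^{-1-\gamma}\}$, which is integrable on $(0,\infty)$.

\begin{lemma}\label{l8.1}
In the setting of Section \ref{s7}, for $s+t\le T$,
\[
\hE_{s,e}\|\si_t\star H\|_2^2\le C\,V^{2(1-\beta)/d}\,n^{d-2}\,\omega(t/n^2).
\]
\end{lemma}

\begin{proof}
Since $\si_t$ has zero sum,
\[
\|\si_t\star H\|_2\le\sum_z|\si_t(z)|\,\|H(\cdot+z)-H\|_2
\le Cn^{(d-1)/2}\sum_z|\si_t(z)|\,|z|^{1/2}.
\]
The last sum is at most $C$ if $t\le1$, and at most $t^{1/4}[\si_t]_{\sqrt t}$ if
$t\ge1$. Proposition \ref{p7.2} then gives the claim for $t\le2n^2$.

For $t>2n^2$ we write $\si_t=\si_{t/2}K_{t/2,t}$. Then
$\|\si_t\star H\|_1\le n^d\|\si_{t/2}\|_1$, and by Lemma \ref{l3.1}
$\|\si_t\star H\|_\infty\le C(n^2/t)^\gamma\|\si_{t/2}\|_1$. We multiply the two bounds
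and use Proposition \ref{p7.2} again.
\end{proof}

\begin{thm}\label{t8.2}
For all $u\ge0$ and all $H$ as in \eqref{8.1},
\begin{equation}\label{8.2}
\Var_{\mu_\rho}(P_uF)\le Cn^d\,(1+u/n^2)^{-\gamma}.
\end{equation}
\end{thm}

\begin{proof}
Let the process start from $\nu_\rho$. By translation invariance
$\sum_x\E K_{0,t}(x,z)=1$. Thus \eqref{5.0}, \eqref{4.1} and Lemma \ref{l3.1} give
\[
\Var_{\nu_\rho}(P_tF)\le\rho\,\sup_x\|D_xP_tF\|\sum_{x,z}\E K_{0,t}(x,z)|H(z)|
\le Cn^d(1+t/n^2)^{-\gamma}.
\]
By \eqref{4.3} and \eqref{4.7},
\begin{equation}\label{8.3}
\Var\big(P_uF(\eta_t)\big)\le Cn^d(1+u/n^2)^{-\gamma}
+\sum_e\int_0^t\hE_{s,e}\|\si_{u+t-s}\star H\|_2^2\,ds .
\end{equation}
Take $u=0$ and $H$ the indicator of a cube. The trivial bound
$\|\si_t\star H\|_2\le2\|H\|_2$ shows that $V(T)<\infty$ for every $T$. We may then use
Lemma \ref{l8.1} in \eqref{8.3}, and we obtain
\[
V(T)\le C+C\,V(T)^{2(1-\beta)/d}.
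\]
The exponent is smaller than $1$, because $d\ge2$ and $\beta>0$. Hence
$\sup_TV(T)<\infty$.

We return to \eqref{8.3} with general $u$ and $H$. By Lemma \ref{l8.1} with $T=t+u$,
its right hand side is at most $Cn^d(1+u/n^2)^{-\gamma}$, uniformly in $t$. The mean of
$P_uF(\eta_t)$ is $\rho\sum_xH(x)$. By Theorem \ref{t1} its law converges, as
$t\to\infty$, to the law of $P_uF$ under $\mu_\rho$. Fatou's lemma gives \eqref{8.2}.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s9}

The first assertion of the theorem is \eqref{8.2} with $u=0$. It shows that Section
\ref{s7} and Lemma \ref{l8.1} apply to the stationary process, with $V$ bounded
independently of $T$. For this process $\hP_{s,e}=\hP_e$ does not depend on $s$. We
write $H_N=H(\cdot/N)$ and $\partial_e=e\cdot\nabla$.

\begin{lemma}\label{l9.1}
For $s>0$ and $H\in C_c^\in(\R^d)$,
\[
\lim_{N\to\infty}N^{-d}\,\hE_e
\big\|N\si_{sN^2}\star H_N-(\partial_eG_sH)(\cdot/N)\big\|_2^2=0 .
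\]
\end{lemma}

\begin{proof}
For $h\in C_c^\infty(\R^d)$ let $\pi_N(h)=N\sum_z\si_{sN^2}(z)h(z/N)$. Given
$\eps\in(0,s)$,
\[
\pi_N(h)=N\sum_z\si_{\eps N^2}(z)\,K_{\eps N^2,sN^2}h_N(z).
\]
We replace the last factor by $G_{s-\eps}h(z/N)$, and call $\Theta$ the largest error
for $|z|\le N$. By Lemma \ref{l7.1} and Corollary \ref{c6.2}, $\Theta\to0$ in
$\hP_e$-measure. For $|z|>N$ the error is bounded, while the weight in
$[\cdot]_{\sqrt\eps N}$ is at least $1/\eps$. Expanding $G_{s-\eps}h$ at the origin and
using \eqref{4.6}, we get
\[
|\pi_N(h)-\partial_eG_{s-\eps}h(0)|\le
\big(C\sqrt\eps+\eps^{-1/2}\Theta\big)\,Z,\qquad
Z=\sqrt\eps N\,[\si_{\eps N^2}]_{\sqrt\eps N}.
\]
By Proposition \ref{p7.2}, $Z$ is bounded in $L^p(\hP_e)$ uniformly in $\eps$ and
$N\ge\eps^{-1/2}$. So $\pi_N(h)\to\partial_eG_sh(0)$ in measure. The convergence holds
in $L^2(\hP_e)$, because $Z':=N[\si_{sN^2}]_N$ is bounded in $L^p(\hP_e)$ and $p>2$.

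Now take $h=H(y+\cdot)$. The function $y\mapsto\pi_N(H(y+\cdot))$ has Lipschitz
constant at most $CZ'$, so the convergence in $L^2(\hP_e)$ is uniform for $y$ in
compact sets. This takes care of the sites $|x|\le RN$. For large $R$, Young's
inequality gives
\[
N^{-d}\sum_{|x|>RN}|N\si_{sN^2}\star H_N(x)|^2\le
C\Big(N\sum_{|z|>RN/2}|\si_{sN^2}(z)|\Big)^2\le CR^{-4}Z'^2 .
\]
Since $\partial_eG_sH$ decays rapidly, we conclude by letting $R\to\infty$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}.}
Let $F_N=N^{-d/2}\sum_xH_N(x)\eta(x)$ and $T>-t$. We apply \eqref{4.2} in the time
interval $[-TN^2,tN^2]$ and compare $Y^N_t(H)$ with
\[
I^{N,T}_t(H)=N^{-d/2-1}\sum_{x,e}\int_{-TN^2}^{tN^2}
(\partial_eG_{t-r/N^2}H)(x/N)\,dM^{x,e}_r .
\]
We bound the first term in \eqref{4.2} by \eqref{8.2}, and the difference of the
stochastic integrals by \eqref{4.7}:
\begin{multline*}
\E\big[Y^N_t(H)-I_t^{N,T}(H)\big]^2\le C(1+t+T)^{-\gamma}\\
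+\sum_e\int_0^{t+T}N^{-d}\,\hE_e
\big\|N\si_{sN^2}\star H_N-(\partial_eG_sH)(\cdot/N)\big\|_2^2\,ds .
\end{multline*}
The integrand tends to $0$ by Lemma \ref{l9.1}, and it is at most $C(1+s^{-1/2})$ by
Lemma \ref{l8.1}. Hence the left hand side vanishes when $N\to\infty$ and then
$T\to\infty$.

A finite linear combination of the variables $I_t^{N,T}(H)$ is the final value of a
martingale with jumps $O(N^{-d/2-1})$. Its bracket is a time integral of smooth spatial
averages of $g_e(\eta_r(x))$. By the ergodicity of $\mu_\rho$, the bracket converges in
$L^1$ to the deterministic expression obtained by replacing $g_i$ by $\Phi_i$. By the
martingale central limit theorem the $I_t^{N,T}(H)$ converge jointly, together with their
covariances, to centered Gaussian variables with covariance
\[
2\sum_i\Phi_i\int_{-T}^{t\wedge t'}dr\int
\partial_iG_{t-r}H(x)\;\partial_iG_{t'-r}H'(x)\,dx .
\]
By Plancherel's formula this tends to \eqref{2.1} as $T\to\infty$. \qed

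\medskip
\noindent{\bf Proof of Corollary \ref{c1}.}
(i) The expression on the left is $\E[Y_0^N(H)Y_0^N(H')]$. The inverse Fourier
transform of $S$ is $-\sum_i\Phi_i\partial_i^2W$, where $W$ is the fundamental solution
of $-\sum_i\Phi_i'\partial_i^2$. Away from the origin this is the function $U$ in
\eqref{2.3}.

(ii) With $\chi_i=\Phi_i/\Phi_i'$ we have
\[
\sum_i\chi_i(|y|^2-d\,y_i^2)=\sum_jy_j^2\Big(\sum_i\chi_i-d\chi_j\Big).
\]
Thus $U\not\equiv0$ when the $\chi_i$ are not all equal, and we can choose $H$ and $H'$
for which the limit in (i) is not zero. The sum in (i) has the form $\sum_zv(z)J_N(z)$,
where $J_N$ is uniformly bounded and vanishes unless $c_1N\le|z|\le c_2N$, for some
$0<c_1<c_2$. So $\sum_{c_1N\le|z|\le c_2N}|v(z)|$ is bounded away from zero for large
$N$. The ball of radius $R$ contains a number of order $\log R$ of disjoint annuli of
this kind.

(iii) The set is open because the $\Phi_i$ are $C^1$. If it is empty, then
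$\Phi_i/\Phi_j$ is constant on $(0,\infty)$. Proposition \ref{p6.1} for the empty
configuration gives $\Phi_i'(0)=g_i(1)$, so the constant is $g_i(1)/g_j(1)$. On the
other hand, by the last assertion of Proposition \ref{p5.1},
\[
|\Phi_i(k)-g_i(k)|\le a_+\,\mu_k\big[|\eta(0)-k|\big]=o(k)\qquad\text{as }k\to\infty,
\]
and the same holds for $j$. Since $g_j(k)\ge a_-k$, it follows that
$g_i(k)/g_j(k)\to g_i(1)/g_j(1)$, contrary to the hypothesis. \qed

\begin{thebibliography}{99}

\bibitem{Andjel} E. D. Andjel, {\em Invariant measures for the zero range process}.
Ann. Probab. {\bf 10} (1982).

\bibitem{ArL} S. Armstrong, J. Lin, {\em Optimal quantitative estimates in stochastic
homogenization for elliptic equations in nondivergence form}. Arch. Ration. Mech. Anal.
{\bf 225} (2017).

\bibitem{AL} M. Avellaneda, F.-H. Lin, {\em Compactness methods in the theory of
homogenization II: equations in non-divergence form}. Comm. Pure Appl. Math. {\bf 42}
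(1989).

\bibitem{vB} H. van Beijeren, {\em Long-range spatial correlations in a simple diffusion
model}. J. Stat. Phys. {\bf 60} (1990).

\bibitem{CY} C.-C. Chang, H.-T. Yau, {\em Fluctuations of one-dimensional
Ginzburg--Landau models in nonequilibrium}. Comm. Math. Phys. {\bf 145} (1992).

\bibitem{DPTV} A. De Masi, E. Presutti, D. Tsagkarogiannis, M. E. Vares, {\em Truncated
correlations in the stirring process with births and deaths}. Electron. J. Probab.
{\bf 17} (2012).

\bibitem{DG} J.-D. Deuschel, X. Guo, {\em Quenched local central limit theorem for
random walks in a time-dependent balanced random environment}. Probab. Theory Related
Fields {\bf 182} (2022).

\bibitem{DGR} J.-D. Deuschel, X. Guo, A. F. Ram\'irez, {\em Quenched invariance
principle for random walk in time-dependent balanced random environment}. Ann. Inst.
H. Poincar\'e Probab. Stat. {\bf 54} (2018).

\bibitem{EK} S. N. Ethier, T. G. Kurtz, {\em Markov processes: characterization and
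convergence}. Wiley (1986).

\bibitem{GLMS} P. L. Garrido, J. L. Lebowitz, C. Maes, H. Spohn, {\em Long-range
correlations for conservative dynamics}. Phys. Rev. A {\bf 42} (1990).

\bibitem{GOS} G. Giacomin, S. Olla, H. Spohn, {\em Equilibrium fluctuations for
$\nabla\varphi$ interface model}. Ann. Probab. {\bf 29} (2001).

\bibitem{GNO} A. Gloria, S. Neukamm, F. Otto, {\em A regularity theory for random
elliptic operators}. Milan J. Math. {\bf 88} (2020).

\bibitem{GLS} G. Grinstein, D.-H. Lee, S. Sachdev, {\em Conservation laws, anisotropy,
and ``self-organized criticality'' in noisy nonequilibrium systems}. Phys. Rev. Lett.
{\bf 64} (1990).

\bibitem{JM} M. Jara, O. Menezes, {\em Non-equilibrium fluctuations of interacting
particle systems}. arXiv:1810.09526.

\bibitem{KT} H.-J. Kuo, N. S. Trudinger, {\em Evolving monotone difference operators on
general space-time meshes}. Duke Math. J. {\bf 91} (1998).

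\bibitem{LS} C. Landim, S. Sethuraman, {\em Non-equilibrium fluctuations of gradient
exclusion processes in dimension $d\le3$}. arXiv:2609.37897.

\bibitem{Maes} C. Maes, {\em Kinetic limit of a conservative lattice gas dynamics
showing long-range correlations}. J. Stat. Phys. {\bf 61} (1990).

\bibitem{MR} C. Maes, F. Redig, {\em Long-range spatial correlations for anisotropic
zero-range processes}. J. Phys. A {\bf 24} (1991).

\bibitem{NS} A. Naddaf, T. Spencer, {\em On homogenization and scaling limit of some
gradient perturbations of a massless free field}. Comm. Math. Phys. {\bf 183} (1997).

\bibitem{Spohn} H. Spohn, {\em Long range correlations for stochastic lattice gases in a
non-equilibrium steady state}. J. Phys. A {\bf 16} (1983).

\end{thebibliography}

\end{document}
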